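\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\FF{\mathfrak F}
\def\PP{\mathcal P}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\SO{\mathrm{SO}}

\begin{document}

\title{Countable Actions of Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ulam's problem, Lie group, locally compact group, countable index, stabilizer}
\subjclass[2020]{22E15, 20B07, 22D05, 03C60}

\begin{abstract}Every Lie group acts faithfully on a countable set, which answers a question of Ulam. So does every second countable locally compact group, and every group generated by countably many finite-dimensional families whose relations are analytic conditions on the parameters. For a connected Lie group the action can be chosen transitive if and only if the centre is discrete. For a connected locally compact group we determine the least size of a set on which it acts faithfully.\end{abstract}
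\maketitle

\section*{Introduction}
In Problem 95 of the Scottish Book \cite{Ma15}, Schreier and Ulam ask whether the additive group of the reals can act faithfully on a countable set, and record that it can. Ulam \cite{Ul60} went on to ask the same of $\SO_3(\R)$, and of an arbitrary Lie group; these questions appear as Problem 15.8 in the Kourovka Notebook \cite{KN}. The groups are taken as abstract groups, so no continuity is required. Thomas \cite{Th99} and Kallman \cite{Ka00} used valuations to show that $\GL_n(K)$ has such an action for any field $K$ of size at most continuum; see also Ershov and Churkin \cite{EC04}. Monod \cite{Mo22} treated nilpotent Lie groups, which need not be linear. The strongest result known to us is due to Conversano and Monod \cite{CM24}. They settle the case of Lie groups with a linear Levi component, and of amenable second countable locally compact groups, and they reduce Ulam's problem to simple Lie groups. This leaves the non-linear simple groups, such as the proper connected covers of $\SL_n(\R)$.

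Given a covering $\tilde G\to G$ of a linear group, it would suffice to find a section which is a homomorphism on some subgroup of countable index. As the fibres are countable, a section resembles a {\em bounded} map in the sense of Lascar \cite{La92}, one which sends each element into the algebraic closure of that element and a small fixed set of parameters. Now Wagner \cite[Theorem 2.1]{Wa20} has a method for such maps, by which he proves that in a simple theory a bounded automorphism $\sigma$ of a group with trivial almost centre is hyperdefinable. He takes the stabilizer $S$ of the type of $(g,\sigma(g))$ for generic $g$. Genericity makes the projection of $S$ a subgroup of bounded index, and boundedness confines the fibre of $S$ over $1$ to the closure of the parameters. Once this fibre is shown to be trivial, $S$ is the graph of a homomorphism.

Our argument over the reals has a similar shape: we look for a stabilizer of countable index which contains no non-trivial element of the closure of the parameters. There are two obstacles. The reals realize continuum many types, and the fibre we have to kill is central, so that nothing can be gained from centralizers. We therefore consider types only up to precision $2^{-m}$. Each precision has its own stabilizer, and together these generate a subgroup of countable index. A relation in this subgroup holds at an independent tuple, and hence identically; by making nearby variables equal we can then remove the stabilizers from it one at a time, starting with the finest.

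The argument uses no structure theory, and applies to any group generated by countably many families with analytic relations (Theorem \ref{main}). We obtain:
\begin{itemize}
\item Every Lie group acts faithfully on a countable set (Corollary \ref{ulam}).
\item Every countable subgroup of a Lie group is a retract of a subgroup of countable index (Corollary \ref{retract}).
\item A connected Lie group has a faithful transitive action on a countable set if and only if its centre is discrete (Corollary \ref{transitive}).
\end{itemize}
In the last section we turn to a locally compact group $G$ and an infinite cardinal $\kappa$. If $G$ has weight at most $\kappa$, it acts faithfully on a set of size $\kappa$. If $G$ is connected, such an action exists precisely when $|G|\le2^\kappa$ and $G/Z(G)$ has weight at most $\kappa$.

\section{Preliminaries}
We work in ZFC. Finite sets count as countable, {\em analytic} means real analytic, and topological groups are Hausdorff. Lie groups are real, finite-dimensional and second countable, and carry their usual analytic structure. Throughout, $\kappa$ is an infinite cardinal.

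\begin{definition} A group is {\em $\kappa$-representable} if it acts faithfully on a set of size at most $\kappa$. For $\kappa=\aleph_0$ we say {\em countably representable}.\end{definition}

Passing between points and their stabilizers, one sees that a group is $\kappa$-representable if and only if it has a family of at most $\kappa$ subgroups of index at most $\kappa$ whose intersection is trivial.

We need a substitute for a transcendence basis of $\R$ which takes account of countably many given analytic functions. Closure operators of this kind are familiar from o-minimality and from Wilkie's work \cite{Wi08}. The little we use can be proved directly.

\begin{definition} A {\em box} in $\R^n$ is a product of $n$ non-empty bounded open intervals with rational endpoints; we allow the one-point box $\R^0$. A subset $Z$ of a box $D$ is {\em analytic} if $D$ has a cover by open subsets $U$ such that $Z\cap U$ is the common zero set of countably many analytic functions on $U$.\end{definition}

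An analytic subset is closed in $D$. The cover can be taken countable, and we then call the countable set of all functions involved a {\em system of equations} for $Z$. Fixing the values of some variables in an analytic set yields an analytic set.

\begin{definition} Let $\FF$ be a set of real-valued analytic functions, each defined on an open subset of some $\R^n$. An {\em $\FF$-function} is a function on an open subset of some $\R^n$ which agrees near each point with a member of $\FF$. An {\em $\FF$-map} is a map to some $\R^k$, with $k\ge0$, whose components are $\FF$-functions. We call $\FF$ {\em closed} if
\begin{enumerate}
\item polynomials over $\Q$ are $\FF$-functions;
\item partial derivatives and composites of $\FF$-maps are $\FF$-maps;
\item whenever $u(\bar x,y)$ is an $\FF$-function with $u(\bar a,c)=0$ and $\partial_yu(\bar a,c)\ne0$, there is an $\FF$-function $v$ defined near $\bar a$ with $v(\bar a)=c$.
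\end{enumerate}\end{definition}

If $\FF$ is countable, there are only countably many $\FF$-maps on a given box, since each is determined by its germ at any chosen point.

\begin{lemma}\label{closed} Any countable set of analytic functions is contained in a countable closed one.\end{lemma}
\begin{proof} Let $\FF_0$ consist of the given functions and the polynomials over $\Q$. To obtain $\FF_{i+1}$ from $\FF_i$, add all partial derivatives, and all composites $u\circ(v_1,\ldots,v_k)$ with $k\ge0$ on their natural domains. Moreover, for each $u(\bar x,y)\in\FF_i$ add countably many analytic functions of $\bar x$ whose graphs cover the set where $u=0$ and $\partial_yu\ne0$. These exist by the implicit function theorem and the Lindel\"of property. As the three conditions are local, $\bigcup_i\FF_i$ is closed.\end{proof}

For the next definition and the two lemmas which follow it, fix a closed set $\FF$.

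\begin{definition} A set $B\subseteq\R$ is {\em independent} if any $\FF$-function which vanishes at a tuple of distinct elements of $B$ vanishes in a neighbourhood of that tuple. A {\em basis} is a maximal independent set.\end{definition}

The empty set is independent and independence has finite character, so a basis exists by Zorn's lemma. It contains no rational $q$, because of the function $x-q$.

\begin{lemma}\label{span} Let $B$ be a basis. Every real $c$ is of the form $v(\bar b)$, where $\bar b$ is a tuple from $B$ and $v$ is an $\FF$-function defined near $\bar b$.\end{lemma}
\begin{proof} We may assume $c\notin B$. By maximality there are a tuple $\bar b$ of distinct elements of $B$, a box $D\times J$ containing $(\bar b,c)$, and an $\FF$-function $u$ on $D\times J$ which vanishes at $(\bar b,c)$, but not identically.

Suppose $u(\bar b,y)=0$ for all $y\in J$. For rational $q\in J$ the $\FF$-function $u(\bar x,q)$ then vanishes at $\bar b$, hence near $\bar b$, and hence on $D$. By continuity $u=0$, a contradiction. So $c$ is a zero of $u(\bar b,y)$ of some finite order $k\ge1$, and we apply condition (3) to $\partial_y^{k-1}u$.\end{proof}

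\begin{lemma}\label{generic} Let $u:D\to E$ be an $\FF$-map between boxes, and $Z\subseteq E$ an analytic set with a system of equations in $\FF$. Let $\bar b\in D$ be a tuple of distinct elements of a basis. If $u(\bar b)\in Z$, then $u(D)\subseteq Z$.\end{lemma}
\begin{proof} Let $D_0$ be the interior of $u^{-1}(Z)$. Given $\bar a\in D$, choose an open set $U$ containing $u(\bar a)$ in which $Z$ is the common zero set of functions $e_i\in\FF$, and a box $D'\subseteq D$ containing $\bar a$ with $u(D')\subseteq U$. The $e_i\circ u$ are $\FF$-functions on $D'$. If $\bar a=\bar b$, each of them vanishes near $\bar b$ by independence. If $\bar a$ is in the closure of $D_0$, each of them vanishes on the non-empty open set $D'\cap D_0$. In either case they all vanish on $D'$ by analyticity, so $\bar a\in D_0$. Thus $D_0$ is non-empty, open and closed in the connected set $D$.\end{proof}

The following facts will only be used in Section \ref{lc}.

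\begin{fact}\label{perm}\begin{enumerate}
\item \cite{dB57} An abelian group of size at most $2^\kappa$ is $\kappa$-representable.
\item \cite{Mc71} In a $\kappa$-representable group, a family of non-abelian subgroups which centralize one another has size at most $\kappa$.
\end{enumerate}\end{fact}

We recall the argument for (2). In the $i$-th subgroup choose $a_i$ and $b_i$, and a point $x_i$ with $a_ib_ix_i\ne b_ia_ix_i$. In a family of size greater than $\kappa$, the tuple $(x_i,a_ix_i,b_ix_i,a_ib_ix_i,b_ia_ix_i)$ is the same for two indices $i\ne j$, and then $a_i$ and $b_j$ do not commute.

\begin{fact}\label{structure} Let $G$ be a locally compact group.\begin{enumerate}
\item {\rm(van Dantzig, Gleason, Yamabe; see \cite[Sections 2.3 and 4.6]{MZ55})} There is an open subgroup $G_1$ such that every neighbourhood of $1$ contains a compact normal subgroup $N$ of $G_1$ for which $G_1/N$ is a Lie group with finitely many components.
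\item {\rm(\cite[Theorem 11]{Iw49}, together with (1))} If $G$ is connected, there are a compact normal subgroup $N$, a connected Lie group $L$ and a continuous homomorphism $\psi:L\to G$ such that $\psi(L)$ centralizes $N$ and $G=N\psi(L)$.
\item \cite[Theorem 9.24]{HM13} If $G$ is compact and connected, there is a continuous homomorphism $\chi$ from a product of compact simply connected simple Lie groups to $G$, with totally disconnected kernel, such that $G=Z(G)\cdot\mathrm{im}\,\chi$.
\end{enumerate}\end{fact}

\section{Stabilizers in analytically generated groups}
Let $G$ be an abstract group, and $\PP$ a countable set of maps $p:D_p\to G$, where each $D_p$ is a box. A {\em word} is a map
$$w:D_{p_1}\times\cdots\times D_{p_r}\to G,\qquad(\bar x_1,\ldots,\bar x_r)\mapsto p_1(\bar x_1)^{\epsilon_1}\cdots p_r(\bar x_r)^{\epsilon_r},$$
with $r\ge0$, $p_i\in\PP$ and $\epsilon_i=\pm1$. Its domain is a box, denoted by $D_w$. There are countably many words.

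\begin{definition} A subset $X$ of $G$ is {\em analytic} if $w^{-1}(X)$ is an analytic subset of $D_w$ for every word $w$. We say that $G$ is {\em analytically generated} (by $\PP$) if the images of the maps in $\PP$ generate $G$, and $\{1\}$ is analytic.\end{definition}

\begin{remark}\label{lie} A Lie group $G$ is analytically generated: take for $\PP$ countably many analytic maps from boxes whose images cover $G$. All words are then analytic maps, so every closed analytic submanifold of $G$, and in particular $\{1\}$, is analytic in our sense.\end{remark}

\begin{remark}\label{constants} Let $G$ be analytically generated. Every element of $G$ is a value of a word. So if we add to $\PP$ countably many elements of $G$, viewed as maps on $\R^0$, the new words are old words with some variables fixed, and the analytic subsets of $G$ stay the same. In particular every singleton $\{g\}$ is analytic, as one sees from the words $w(\bar x)g^{-1}$.\end{remark}

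\begin{theorem}\label{main} Let $G$ be an analytically generated group, $\Lambda$ a countable subgroup, and $\mathcal X$ a countable family of analytic subsets of $G$, none of which contains $1$. Then there are subgroups $H_0\ge H_1\ge\cdots$ of countable index in $G$, all normalized by $\Lambda$, such that $\bigcap_mH_m=\{1\}$ and $H_0\cap X=\emptyset$ for all $X\in\mathcal X$. In particular, $G$ is countably representable.\end{theorem}

\begin{proof} By Remark \ref{constants} we may assume $\Lambda\subseteq\PP$. By Lemma \ref{closed} there is a countable closed set $\FF$ which contains a system of equations for $w^{-1}(X)$, for every word $w$ and every $X\in\mathcal X\cup\{\{1\}\}$. Let $B$ be a basis for $\FF$.

For $m<\omega$ an {\em $m$-interval} is an open interval $(k2^{-m},(k+1)2^{-m})$ with $k\in\mathbb Z$, and an {\em $m$-box} is a finite product of $m$-intervals. As $B$ contains no rationals, every tuple from $B$ lies in a unique $m$-box. An {\em $m$-term} is a map $f=w\circ u:D\to G$, where $D$ is an $m$-box, $w$ is a word and $u:D\to D_w$ is an $\FF$-map. There are countably many $m$-terms. Put
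$$G_m=\{f(\bar b): f\text{ an $m$-term, $\bar b$ a tuple from $B$ in the domain of $f$}\},$$
where $\bar b$ may have repeated entries.

If $f$ and $f'$ are $m$-terms, so are the maps $f(\bar x)f'(\bar x')^{\pm1}$ on the product of their domains. Hence $G_m$ is a subgroup of $G$, and it contains $\Lambda$. For $n\ge m$ the restriction of an $m$-term to an $n$-box inside its domain is an $n$-term, so $G_m\le G_n$. Moreover
\begin{equation}\label{union}G=\bigcup_{m<\omega}G_m.\end{equation}
Indeed, any $g\in G$ is of the form $w(\bar a)$ for a word $w$. By Lemma \ref{span}, applied to each coordinate, $\bar a=u(\bar b)$ for a tuple $\bar b$ from $B$ and an $\FF$-map $u$ defined near $\bar b$. For large $m$ the $m$-box of $\bar b$ is contained in the open set $u^{-1}(D_w)$, and then $g\in G_m$.

In every $m$-interval which meets $B$ choose one element of $B$, and let $r_m:B\to B$ send $b$ to the element chosen in its $m$-interval. We apply $r_m$ to tuples coordinatewise. Note that $r_m\circ r_n=r_m$ for $n\ge m$. We claim that for every $m$-term $f=w\circ u$, every tuple $\bar b$ from $B$ in its domain $D$, and every $X\in\mathcal X\cup\{\{1\}\}$,
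\begin{equation}\label{collapse}f(\bar b)\in X\quad\text{implies}\quad f(r_m\bar b)\in X.\end{equation}
To see this, let $\bar c$ list the entries of $\bar b$ without repetition, and write $\bar b=\pi(\bar c)$, where each component of $\pi$ is a coordinate function. If $D'$ is the $m$-box of $\bar c$, then $\pi(D')\subseteq D$. Lemma \ref{generic}, applied to $u\circ\pi:D'\to D_w$ and $w^{-1}(X)$, yields $f(\pi(D'))\subseteq X$. Since $r_m\bar c\in D'$ and $\pi(r_m\bar c)=r_m\bar b$, the claim follows.

Now define
$$\rho_m:G_m\to G_m,\qquad f(\bar b)\mapsto f(r_m\bar b).$$
If $f(\bar b)=f'(\bar b')$, then (\ref{collapse}) for the $m$-term $f(\bar x)f'(\bar x')^{-1}$ and $X=\{1\}$ gives $f(r_m\bar b)=f'(r_m\bar b')$. So $\rho_m$ is well defined, and the $m$-term $f(\bar x)f'(\bar x')$ shows that it is a homomorphism. The tuple $r_m\bar b$ depends only on the domain of $f$, so $\rho_m$ has countable image. Again by (\ref{collapse}),
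\begin{equation}\label{preserve}\rho_m(X\cap G_m)\subseteq X\quad\text{for all }X\in\mathcal X.\end{equation}
Finally, let $n\ge m$ and $g=f(\bar b)$ for an $m$-term $f$. Restricting $f$ to the $n$-box of $\bar b$ we get $\rho_n(g)=f(r_n\bar b)$. As $r_n\bar b$ is again a tuple from $B$ in the domain of $f$,
\begin{equation}\label{tower}\rho_n(g)\in G_m\quad\text{and}\quad\rho_m(\rho_n(g))=\rho_m(g)\qquad\text{for $g\in G_m$ and $n\ge m$.}\end{equation}

Put
$$S_m=\ker\rho_m,\qquad H_{m,n}=\langle S_m,\ldots,S_n\rangle\le G_n,\qquad H_m=\bigcup_{n\ge m}H_{m,n}.$$
The $H_m$ form a descending chain of subgroups. They are normalized by $\Lambda$, since $S_n$ is normal in $G_n$ and $\Lambda\le G_n$. For $n\ge m$ the group $G_n$ is covered by countably many left cosets of $S_n\le H_m$. So $H_m$ has countable index in $G$ by (\ref{union}).

By (\ref{tower}) we have $\rho_n(S_k)\le S_k$ for $k<n$, whereas $\rho_n(S_n)$ is trivial. Therefore
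\begin{equation}\label{descent}\rho_n(H_{m,n})\le H_{m,n-1}\quad\text{for }n>m.\end{equation}

Suppose some $X\in\mathcal X$ meets $H_0$. Take $n$ minimal such that there is $h\in X\cap H_{0,n}$. Then $\rho_n(h)\in X$ by (\ref{preserve}). For $n=0$ this means $1\in X$, and for $n>0$ it contradicts the minimality of $n$ by (\ref{descent}). Hence $H_0\cap X=\emptyset$.

Next, we show by induction on $n\ge m$ that $H_{m,n}\cap G_m\le S_m$. This is clear for $n=m$. If $n>m$ and $g\in H_{m,n}\cap G_m$, then $\rho_n(g)\in H_{m,n-1}\cap G_m$ by (\ref{tower}) and (\ref{descent}), whence $\rho_m(g)=\rho_m(\rho_n(g))=1$. It follows that
\begin{equation}\label{trace}H_m\cap G_m=S_m.\end{equation}

To conclude, consider $g\ne1$. By (\ref{union}) we have $g=f(\bar b)$ for some $k$-term $f=w\circ u$. The set $f^{-1}(1)=u^{-1}(w^{-1}(1))$ is closed in the domain of $f$ and does not contain $\bar b$. So it misses the $m$-box of $\bar b$ for some $m\ge k$. Then $g\in G_m$ and $\rho_m(g)=f(r_m\bar b)\ne1$, and (\ref{trace}) gives $g\notin H_m$. Thus $\bigcap_mH_m=\{1\}$.\end{proof}

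\begin{remark} Think of the values $f(\bar b)$ of a fixed $m$-term as having the same type up to precision $2^{-m}$. Then $S_m$ is the corresponding stabilizer: it consists exactly of the quotients $f(\bar b')^{-1}f(\bar b)$, for all $m$-terms $f$. Such a quotient is killed by $\rho_m$ because $r_m\bar b=r_m\bar b'$; conversely, if $f(\bar b)\in S_m$, then $f(\bar b)=f(r_m\bar b)^{-1}f(\bar b)$.\end{remark}

\begin{corollary}\label{ulam} Every Lie group acts faithfully on a countable set. So does any group of diffeomorphisms of a connected second countable analytic manifold $M$ which is generated by countably many analytic actions of Lie groups.\end{corollary}
\begin{proof} The first assertion follows from Remark \ref{lie} and Theorem \ref{main}. For the second, cover each of the Lie groups by countably many analytic maps from boxes, and let $\PP$ consist of the resulting families of diffeomorphisms. For every word $w$ the map $(\bar x,y)\mapsto w(\bar x)(y)$ is analytic on $D_w\times M$. By Grauert's theorem \cite{Gr58} there is an analytic embedding $\iota:M\to\R^N$. Then $w^{-1}(1)$ is defined by the analytic equations $\iota(w(\bar x)(y))=\iota(y)$, where $y$ runs through a countable dense subset of $M$. So the group is analytically generated.\end{proof}

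\begin{corollary}\label{retract} Let $\Lambda$ be a countable subgroup of an analytically generated group~$G$.\begin{enumerate}
\item $\Lambda$ is a retract of a subgroup of countable index in $G$.
\item Any action of $\Lambda$ on a countable set $Y$ extends to a faithful action of $G$ on a countable set containing $Y$.
\item If $\Lambda$ is normal, then $G\to G/\Lambda$ has a homomorphic section over a subgroup of countable index. In particular this holds for any covering of Lie groups.
\end{enumerate}\end{corollary}
\begin{proof} Apply Theorem \ref{main} with $\mathcal X=\{\{\lambda\}:\lambda\in\Lambda,\ \lambda\ne1\}$. Then $K=H_0\Lambda$ is a semidirect product $H_0\rtimes\Lambda$, which gives (1). For (2), let $K$ act on $Y$ through the retraction. The induced $G$-set $G\times_KY$ is countable and contains the $\Lambda$-set $Y$; we take its disjoint union with a faithful countable $G$-set. For (3), note that $H_0$ maps isomorphically onto a subgroup of countable index in $G/\Lambda$.\end{proof}

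\begin{corollary}\label{transitive} A connected Lie group $G$ has a faithful transitive action on a countable set if and only if $Z(G)$ is discrete.\end{corollary}
\begin{proof} Being a closed subgroup of a Lie group, $Z(G)$ is discrete if and only if it is countable. The centre of a transitive permutation group acts freely, so the condition is necessary.

Conversely, suppose $Z(G)$ is countable and $G\ne\{1\}$. Take an analytic chart $\varphi$ with $\varphi(1)=0$ whose image contains the closed unit ball. For $j\ge1$ let $U_j$ be the preimage of the open ball of radius $1/j$, and $X_j$ the preimage of its boundary sphere. So $X_j$ is a compact analytic submanifold, and is the boundary of $U_j$ in $G$. Apply Theorem \ref{main} to the family consisting of the $X_j$ and the singletons $\{z\}$ with $1\ne z\in Z(G)$. Each $H_0\cap U_j$ is then open and closed in $H_0$, so $\{1\}$ is the only connected subset of $H_0$ containing $1$.

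Let $N\le H_0$ be the kernel of the action on $G/H_0$, and $h\in N$. The set $\{ghg^{-1}h^{-1}:g\in G\}$ is connected, contains $1$ and lies in $N$. Hence it is trivial, and $h\in Z(G)\cap H_0=\{1\}$.\end{proof}

\begin{remark} The restriction to finite dimension in Corollary \ref{ulam} is needed, even for separable nilpotent groups; this follows by a pigeonhole argument in the spirit of \cite{Mc71}. Let $V$ be the real Hilbert space with orthonormal basis $(e_s:s\in2^{<\omega})$, and consider the Heisenberg group $V\times V\times\R$ with product
$$(a,b,z)(a',b',z')=(a+a',b+b',z+z'+\langle a,b'\rangle).$$
Let $H$ be a subgroup of countable index. Then $C=\{z:(0,0,z)\in H\}$ has countable index in $\R$, and so is dense. Any real $z$ is thus the sum of an absolutely convergent series $\sum_nc_n$ with $c_n\in C$. For $\alpha\in2^\omega$ put
$$a_\alpha=\sum_n|c_n|^{1/2}e_{\alpha|n}\qquad\text{and}\qquad b_\alpha=\sum_n\mathrm{sgn}(c_n)|c_n|^{1/2}e_{\alpha|n}.$$
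There are $\alpha\ne\beta$ such that $(a_\alpha-a_\beta,0,0)$ and $(0,b_\alpha-b_\beta,0)$ both lie in $H$. Taking their commutator we get $2z-2\sum_{n\le N}c_n\in C$, where $N$ is maximal with $\alpha|N=\beta|N$. So $2z\in C$, and $C=\R$. Hence the centre acts trivially on every countable set on which the group acts.\end{remark}

\section{Actions of locally compact groups}\label{lc}
Recall that the {\em weight} of a topological space is the least size of a base for its topology.

\begin{theorem}\label{weight} A locally compact group $G$ of weight at most $\kappa$ is $\kappa$-representable. In particular, a second countable locally compact group acts faithfully on a countable set.\end{theorem}
\begin{proof} Take $G_1$ as in Fact \ref{structure}(1). Its cosets are disjoint open sets, so its index is at most $\kappa$. Using a base of neighbourhoods of $1$, we find normal subgroups $(N_i:i<\kappa)$ of $G_1$ with trivial intersection such that every $G_1/N_i$ is a Lie group. By Corollary \ref{ulam} each $N_i$ is a countable intersection of subgroups of countable index in $G_1$. Altogether we get at most $\kappa$ subgroups of index at most $\kappa$ in $G$, with trivial intersection.\end{proof}

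The weight need not be the least possible size, as the centre can be large. For connected groups this is the only reason.

\begin{theorem} A connected locally compact group $G$ is $\kappa$-representable if and only if $|G|\le2^\kappa$ and $G/Z(G)$ has weight at most $\kappa$.\end{theorem}
\begin{proof} Put $Z=Z(G)$. Write $G=N\psi(L)$ as in Fact \ref{structure}(2), and let $N^0$ be the connected component of $N$. The quotient of $G$ by the closure of the normal subgroup $N^0\psi(L)$ is connected, and is a quotient of the profinite group $N/N^0$. So $N^0\psi(L)$ is dense. It is contained in $N^0C_G(N)$, which is closed since $N^0$ is compact. Hence $G=N^0C_G(N)$, and $N=N^0Z(N)$. It follows that both $Z(N)$ and $Z(N^0)$ centralize $N$ and $\psi(L)$, and so lie in $Z$. Applying Fact \ref{structure}(3) to $N^0$, we obtain a continuous homomorphism
$$\theta:P=L\times\prod_{i\in I}K_i\to G\qquad\text{with}\qquad G=Z\,\theta(P),$$
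where the $K_i$ are compact connected simple Lie groups with $\theta(K_i)\ne\{1\}$. The groups $\theta(K_i)$ centralize one another. They are perfect and non-trivial, so neither they nor their images in $G/Z$ are abelian. The group $P$ is locally compact and $\sigma$-compact, of weight at most $|I|+\aleph_0$.

Suppose $G$ is $\kappa$-representable. Then $|G|\le2^\kappa$, and $|I|\le\kappa$ by Fact \ref{perm}(2). The continuous surjection $P\to G/Z$ is open by the open mapping theorem for $\sigma$-compact locally compact groups. So $G/Z$ has weight at most $\kappa$.

Conversely, suppose $|G|\le2^\kappa$ and $G/Z$ has weight at most $\kappa$. By Theorem \ref{weight} the group $G/Z$ is $\kappa$-representable, so again $|I|\le\kappa$ by Fact \ref{perm}(2). Thus $P/\ker\theta$ is locally compact of weight at most $\kappa$, and the abstractly isomorphic group $\theta(P)$ is $\kappa$-representable. Let $(H_j:j<\kappa)$ be subgroups of index at most $\kappa$ in $\theta(P)$ with trivial intersection. Then $ZH_j$ has index at most $\kappa$ in $G$. Moreover $H_j$ is normal in $ZH_j$, and the quotient is abelian of size at most $2^\kappa$. By Fact \ref{perm}(1) the group $H_j$ is an intersection of at most $\kappa$ subgroups of index at most $\kappa$ in $ZH_j$, and hence in $G$. Letting $j$ vary, we see that $G$ is $\kappa$-representable.\end{proof}

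No theorem of \cite{Wa20} is applied above, as the theory of the reals is not simple. What our proof has in common with that paper is the use of a stabilizer of generic elements, with the two tasks of bounding its index and controlling its intersection with the closure of the parameters. The description of points by analytic functions on rational boxes, evaluated at a transcendence basis, is due to Schmerl \cite{Sc00}, who used it to construct countable colourings of Euclidean space. The homomorphisms $\rho_m$ play the part of reduction modulo an ideal of a valuation ring in \cite{Th99, Ka00}. Such reductions cannot split the coverings. Any non-zero proper ideal $J$ of a valuation ring of $\R$ has a negative element $t\in1+J$, and the commuting matrices $\mathrm{diag}(t,t^{-1},1)$ and $\mathrm{diag}(t,1,t^{-1})$ have non-commuting lifts to the double cover of $\SL_3(\R)$. Our $\rho_m$ is only defined on elements which can be followed continuously across an $m$-box, and it is the compatibility (\ref{tower}) which allows us to combine these partial maps.

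Finally, the basis $B$ comes from the axiom of choice, and something non-constructive is unavoidable. A subgroup of countable index in a Lie group is non-meagre, so by Pettis' theorem it is open if it has the Baire property. For a connected Lie group, no proper subgroup of countable index can therefore have the Baire property.

\begin{thebibliography}{99}
\bibitem{dB57} N. G. de Bruijn, {\em Embedding theorems for infinite groups}, Indag. Math. 19 (1957), 560--569.
\bibitem{CM24} A. Conversano and N. Monod, {\em Lie groups in the symmetric group: reducing Ulam's problem to the simple case}, J. Algebra (2024).
\bibitem{EC04} Yu. L. Ershov and V. A. Churkin, {\em On a problem of Ulam}, Dokl. Akad. Nauk 399 (2004), 307--309.
\bibitem{Gr58} H. Grauert, {\em On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958), 460--472.
\bibitem{HM13} K. H. Hofmann and S. A. Morris, {\em The Structure of Compact Groups}, 3rd ed., De Gruyter, 2013.
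\bibitem{Iw49} K. Iwasawa, {\em On some types of topological groups}, Ann. of Math. 50 (1949), 507--558.
\bibitem{Ka00} R. R. Kallman, {\em Every reasonably sized matrix group is a subgroup of $S_\infty$}, Fund. Math. 164 (2000), 35--40.
\bibitem{KN} E. I. Khukhro and V. D. Mazurov (eds.), {\em Unsolved Problems in Group Theory. The Kourovka Notebook}, arXiv:1401.0300.
\bibitem{La92} D. Lascar, {\em Les automorphismes d'un ensemble fortement minimal}, J. Symbolic Logic 57 (1992), 238--251.
\bibitem{Ma15} R. D. Mauldin (ed.), {\em The Scottish Book}, 2nd ed., Birkh\"auser, 2015.
\bibitem{Mc71} R. McKenzie, {\em A note on subgroups of infinite symmetric groups}, Indag. Math. 33 (1971), 53--58.
\bibitem{Mo22} N. Monod, {\em Lie groups as permutation groups: Ulam's problem in the nilpotent case}, J. Group Theory 25 (2022), 851--865.
\bibitem{MZ55} D. Montgomery and L. Zippin, {\em Topological Transformation Groups}, Interscience, 1955.
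\bibitem{Sc00} J. H. Schmerl, {\em Avoidable algebraic subsets of Euclidean space}, Trans. Amer. Math. Soc. 352 (2000), 2479--2489.
\bibitem{Th99} S. Thomas, {\em Infinite products of finite simple groups II}, J. Group Theory 2 (1999), 401--434.
\bibitem{Ul60} S. M. Ulam, {\em A Collection of Mathematical Problems}, Interscience, 1960.
\bibitem{Wa20} F. O. Wagner, {\em Bounded morphisms}, arXiv preprint, 2015; version of 7 July 2020.
\bibitem{Wi08} A. J. Wilkie, {\em Some local definability theory for holomorphic functions}, in: Model Theory with Applications to Algebra and Analysis, vol. 1, Cambridge University Press, 2008, 197--213.
\end{thebibliography}

\end{document}
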